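# Inhomogeneous Balescu–Lenard equation as a limit of a test particle coupled to a confined mean field system

Claude

*Autonomous unpublished manuscript*

**Abstract.** A test particle is coupled with strength $\varepsilon$ to $N$ interacting particles, confined near a stable integrable state. The dynamics is Hamiltonian, and the test particle interacts with the same $N$ particles at all times. For $N^{-1/40}\le\varepsilon\ll1$, we prove that its action converges on the timescale $\varepsilon^{-2}$ to the diffusion associated with the inhomogeneous Balescu–Lenard equation, collective effects included. The proof rests on an integration by parts in the initial angles, along directions which leave a discrete record of the past trajectory unchanged.

## 1 Introduction

### 1.1 Motivation

A plasma or a star cluster first settles into a stationary state of the Vlasov equation. It then evolves slowly, under the fluctuations caused by the finite number of its particles. Lenard [15] and Balescu [1] found the kinetic equation of this second stage for homogeneous plasmas. For confined systems, whose particles follow bounded orbits, it was written in angle-action variables by Heyvaerts [12] and Chavanis [3]. The actions diffuse because of resonances between orbits, and each resonance is screened by the collective response of the system. These derivations are formal.

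The theorems which reach a relaxation time mostly rely on dispersion. This is the case for a particle in a weak random potential [13, 7] and for a heavy particle in a free gas [6]. It is also the case in [2], where the linear Landau equation is derived for a tagged particle in mean field interaction with a free gas, in dimension $d\ge4$ and in a box large enough for recollisions to be negligible. In these models, the particle keeps meeting parts of the medium that it has not yet seen.

A confined system offers no such renewal. Limit theorems are known for finite harmonic baths on time intervals independent of their size [14], and for prescribed periodic random fields without feedback [8]. For interacting particles on a fixed torus, Duerinckx and Saint-Raymond [5] identify the Lenard–Balescu correction up to times $N^r$, $r<1/4$, well before the relaxation time $N$. Duerinckx and Le Bihan [4] reach the relaxation time for a truncated BBGKY hierarchy with added noise.

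In this paper, we reach the relaxation time of a test particle in a confined, interacting and deterministic system, with a coupling polynomially small in $N$. To our knowledge, this is the first such derivation. The test particle has phase $Z=(\theta,J)$ in $\mathbb T^d\times\mathbb R^d$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $d\ge1$. The background particles have phases $z_j=(\theta_j,J_j)$. The Hamiltonian is

$$
H=h_*(J)+\sum_{j=1}^Nh(J_j)+\frac12S\cdot\sigma S+\varepsilon\,u(Z)\cdot S,\qquad S=\frac1{\sqrt N}\sum_{j=1}^Nw(z_j).\tag{1.1}
$$

The functions $h,h_*$ are smooth, with bounded derivatives of every order $\ge2$. The functions $u,w$ take values in $\mathbb R^m$, and are smooth and bounded together with all their derivatives. The matrix $\sigma$ is real and symmetric.

The third term of (1.1) is a mean field interaction with pair potential $N^{-1}w(z)\cdot\sigma w(z')$, whose average field is included in $h$. The test particle feels the fluctuations of the field with a charge $\varepsilon\sqrt N$. Writing $X_g=(\nabla_Jg,-\nabla_\theta g)$, the equations of motion are

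$$
\dot Z=X_{h_*}(Z)+\varepsilon X_u(Z)S,\qquad \dot z_j=X_h(z_j)+\frac1{\sqrt N}X_w(z_j)\varphi,\qquad \varphi=\sigma S+\varepsilon u(Z).\tag{1.2}
$$

### 1.2 Formalism and main result

#### 1.2.1 Initial measure: random phases

Let $f$ be a probability density in the Schwartz class of $\mathbb R^d$, and set
$$\langle g\rangle=(2\pi)^{-d}\iint g(\theta,J)f(J)\,d\theta\,dJ.$$
We assume $\langle w\rangle=0$. We write $\bar w(J)$ for the average of $w$ over $\theta$, and $\tilde w=w-\bar w$.

The initial angles $\vartheta=(\theta_j(0))_{j\le N}$ are independent and uniform. The initial actions are independent of each other and of $\vartheta$, with densities $f_j$ such that $N^{-1}\sum_jf_j=f$. The point $Z(0)$ is deterministic, with a fixed action $J_0$. We require the static part of the fluctuations to be small:

$$
\mathbb E|\bar S|=O(\varepsilon^2),\qquad \bar S:=\frac1{\sqrt N}\sum_j\bar w(J_j(0)).\tag{1.3}
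$$

**Remark 1.1.** If $\bar w=0$, then (1.3) is trivial and the particles may be identically distributed. For general $w$, cut $\mathbb R^d$ into $N$ cells of $f$-mass $1/N$, all but $O(\sqrt N)$ of them of diameter $O(N^{-1/(4d)})$, and draw one action in each cell. Computing the variance of $\bar S$ shows that (1.3) holds for $\varepsilon\ge N^{-1/(8d)}$.

#### 1.2.2 Main result

Set $\Omega=\nabla h$ and $\Omega_*=\nabla h_*$. Let $\Phi_t,\Phi^*_t$ be the flows of $h,h_*$, and put $w_t=w\circ\Phi_t$, $u_t=u\circ\Phi^*_t$. With the bracket $\{g,g'\}=\nabla g\cdot X_{g'}$, the bare covariance and the bare response are the $m\times m$ matrices

$$
\Gamma_0^{\alpha\beta}(t)=\langle\tilde w^\alpha_t\,\tilde w^\beta\rangle,\qquad R_0^{\alpha\beta}(t)=\langle\{w^\alpha_t,w^\beta\}\rangle .
$$

We assume that the background is non-degenerate and linearly stable.

**(A1)** There is $c>0$ such that $|\nabla^2h(J)k|\ge c|k|$ for all $k\in\mathbb R^d$ and $J\in\operatorname{supp}f$.

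**(A2)** The dielectric matrix $\mathsf M(\omega)=I-\int_0^\infty e^{i\omega t}R_0(t)\sigma\,dt$ is invertible for $\operatorname{Im}\omega\ge0$.

The dressed response $R$ is the solution of $R=R_0+R_0\sigma*R$ on $\mathbb R_+$. The dressed covariance is

$$
\Gamma(t)=\iint\mu(dr)\,\Gamma_0(t-r+r')\,\mu(dr')^T,\qquad \mu(dr)=I\,\delta_0(dr)+R(r)\sigma\mathbf 1_{r>0}\,dr .
$$

All these kernels decay faster than any power (Lemma A.1). Let $a(z)$ be the symmetric part of
$$\int_0^\infty\nabla_\theta u(z)\,\Gamma(r)\,\nabla_\theta u_{-r}(z)^Tdr.$$
Fix concentric open balls $B\Subset B'$ with $J_0\in B$. The last assumption says that the test particle diffuses in all directions.

**(A3)** The matrix $\nabla^2h_*$ is invertible on $\overline{B'}$, and there are $\ell_0,c_0>0$ such that $\int_0^{\ell_0}a(\Phi^*_tz)\,dt\ge c_0I$ for all $z\in\mathbb T^d\times\overline{B'}$.

Denote by $\hat u_k,\hat w_k$ the Fourier coefficients in $\theta$. The dressed couplings are
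$$\Psi_{kk'}(J,J')=\hat u_k(J)^T\,\mathsf M(k\cdot\Omega_*(J))^{-1}\,\overline{\hat w_{k'}(J')}.$$

**Theorem 1.** *Assume (A1)–(A3) and (1.3). Let $N\to\infty$ and $\varepsilon\to0$ with $\varepsilon\ge N^{-1/40}$. For every $\tau_*>0$, the process $(J(\varepsilon^{-2}\tau))_{\tau\in[0,\tau_*]}$, stopped when it leaves $B$, converges in law for the uniform topology. The limit is the diffusion started at $J_0$, stopped in the same way, with generator*

$$
\mathcal L\psi=\nabla\cdot(D\nabla\psi)+\Lambda\cdot\nabla\psi,
$$

*where*

$$
D(J)=\pi\sum_{k,k'\ne0}k\otimes k\int\delta\big(k\cdot\Omega_*(J)-k'\cdot\Omega(J')\big)\,|\Psi_{kk'}|^2f(J')\,dJ',\tag{1.4}
$$

$$
\Lambda(J)=\pi\sum_{k,k'\ne0}k\int\delta\big(k\cdot\Omega_*(J)-k'\cdot\Omega(J')\big)\,|\Psi_{kk'}|^2\,k'\cdot\nabla f(J')\,dJ'.\tag{1.5}
$$

The Fokker–Planck equation of the limit is the inhomogeneous Balescu–Lenard equation for a test particle:

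$$
\partial_\tau P=\pi\,\nabla_J\cdot\sum_{k,k'\ne0}k\int\delta(k\cdot\Omega_*-k'\cdot\Omega')\,|\Psi_{kk'}|^2\,(k\cdot\nabla_J-k'\cdot\nabla_{J'})\,P(J)f(J')\,dJ'.
$$

The background need not be thermal. When $f\propto e^{-\beta h}$, one has $\Lambda=-\beta D\Omega_*$, so the diffusion is reversible for $e^{-\beta h_*}$.

**Remark 1.2.** The angular average of $a$ is $D$ (Lemma 2.3). Hence (A3) holds near every point where $D$ is positive definite, $\nabla^2h_*$ is invertible and $\Omega_*$ has rationally independent components. The ball $B$ may contain resonances.

The theorem contains the following statement on Newton's equations in a fixed periodic box.

**Corollary 1.3.** *Let $U$ be a real, even trigonometric polynomial with zero mean, whose frequencies span $\mathbb R^d$. Let $f>0$ be such that*
$$\mathsf e(k,\omega)=1-\hat U(k)\int\frac{k\cdot\nabla f(v)}{k\cdot v-\omega-i0}\,dv$$
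*does not vanish for $\operatorname{Im}\omega\ge0$. Consider the Hamiltonian*

$$
\frac{|V|^2}2+\sum_j\frac{|v_j|^2}2+\frac1{2N}\sum_{i,j}U(x_i-x_j)+\frac qN\sum_jU(X-x_j),
$$

*with independent background particles, uniform in space and of velocity law $f$. If $N^{19/40}\le q\ll N^{1/2}$, then $V(N\tau/q^2)$ converges in law, without stopping, to the diffusion of Theorem 1 with $\Psi_{kk'}=\mathbf 1_{k=k'}\,\hat U(k)/\mathsf e(k,k\cdot V)$.*

*Proof.* Let $w$ list $\cos k\cdot x$ and $\sin k\cdot x$, for one $k$ in each pair $\pm k$ of frequencies. Let $\sigma$ be diagonal with entries $2\hat U(k)$, and take $u=\sigma w$, $\varepsilon=q/\sqrt N$. The vectors $\overline{\hat w_k}$ diagonalize $\mathsf M(\omega)$, with eigenvalues $\mathsf e(k,\omega)$. By translation invariance, $a$ does not depend on $\theta$. Thus $a=D$ is positive definite, and (A3) holds on every ball. The coefficients are bounded, so the radius of $B$ can be sent to infinity. ∎

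### 1.3 Sketch of the proof

**The martingale problem.** On the times considered, the background responds linearly. The field $S$ is then the sum of a dressed free fluctuation and of a polarization term $\varepsilon R*u(Z)$, which produces the friction. The free fluctuation is the divergence of a vector field on the space of initial angles. Integrating by parts should therefore give the diffusion term. This is a finite $N$ version of Novikov's formula [17], which was used formally for this purpose in [9].

**The Lyapunov time.** The integration by parts differentiates the whole past of the test particle. Heuristically, its motion is chaotic with Lyapunov time $\varepsilon^{-2/3}$, so this derivative has size $\exp(c\,\varepsilon^{-4/3})$ at the relaxation time. The vector field acts on the distant past with a strength of only about $N^{-1/2}$, but this does not vanish. A Grönwall argument thus needs $\varepsilon^{-1}$ to be at most a power of $\log N$.

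**Pinning the past.** We record $Z$ at times $\ell,2\ell,\dots$, with $\ell$ much smaller than the Lyapunov time, and treat the recorded values as parameters. The dynamics restarted from these values is stable. There are far fewer of them than initial angles, so a very small correction makes the vector field preserve the record exactly. The past is then never differentiated.

Restarting a trajectory in this way is the device of multiple shooting. The causal change of variables behind it is the one of the Martin–Siggia–Rose formalism [16]. The correction inverts a Gram matrix, as in the Malliavin calculus [18].

**The issues for identical particles.** The exponent $1/40$ is not optimized. The case $\varepsilon=N^{-1/2}$, where the test particle is one of the background particles, is not covered. The background is then itself expected to become chaotic before the relaxation time, whereas our proof needs it to remain stable.

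### 1.4 Notations

Constants, including those in $O(\cdot)$, depend only on the fixed data and on $\tau_*$. All statements are for $\varepsilon$ small enough.

- $T=\tau_*\varepsilon^{-2}$, $\ell=\varepsilon^{-1/20}$, $t_i=i\ell$ and $I_i=[t_{i-1},t_i)$. Note that $N^{-1/2}=O(T^{-10})$.
- $\|\cdot\|_s$ is the supremum over $[0,s]$. We drop the index for the whole interval under consideration. We write $\langle t\rangle=1+|t|$ for a time $t$.
- $X_u$ is a $2d\times m$ matrix and $\nabla_\theta u$ is a $d\times m$ matrix. The angle of the test particle is lifted to $\mathbb R^d$.
- $S^0(t)=N^{-1/2}\sum_jw_t(z_j(0))$ is the free fluctuation, and $\tilde S^0=S^0-\bar S$.
- $\mathcal PF=F+R\sigma*F$ is the dressing operator, convolutions being taken on $[0,t]$.
- For $V\in(\mathbb R^d)^N$, $\partial_V$ is the derivative in $\vartheta$ along $V$, at fixed initial actions, and $|V|_*=\sqrt N\max_j|V_j|$.

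## 2 Convergence of the test particle

In Section 3, we construct a function $Q$ of the initial data, Lipschitz in $\vartheta$, such that

$$
\mathbb P[Q\ge1]=O(\varepsilon^4),\qquad |\partial_VQ|\le C|V|_*.\tag{2.1}
$$

The *good set* is $\mathcal G=\{Q<3\}$. We set $\chi=\chi_0(Q)$, where $\chi_0$ is smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

### 2.1 Martingale problem

For a function $\psi$ of the action, define

$$
\mathcal A\psi=\sum_{\alpha,\beta}\int_0^\infty\Big(\Gamma^{\alpha\beta}(r)\,\big\{\{\psi,u^\alpha\},u^\beta_{-r}\big\}+R^{\alpha\beta}(r)\,\{\psi,u^\alpha\}\,u^\beta_{-r}\Big)dr .\tag{2.2}
$$

Fix $n\ge0$ and $t\in[t_{n+1},t_{n+2}]\cap[0,T]$. The *record* is $Y=(Z(t_1),\dots,Z(t_n))$. Let $\mathcal Y_n$ be the open set of those $y\in(\mathbb R^{2d})^n$ whose $n$ actions lie in $B'$.

**Proposition 2.1.** *Let $G$ be measurable, bounded by $1$, and zero outside $\mathcal Y_n$. Let $\psi(J,y)$ be such that $\nabla_J\psi$ and $\nabla_J^2\psi$ are continuous and bounded by $1$. Then, uniformly in $n$ and $t$,*

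$$
\mathbb E\Big[\chi\,G(Y)\Big(\frac d{dt}\psi(J(t),Y)-\varepsilon^2\mathcal A\psi(Z(t),Y)\Big)\Big]=O(\varepsilon^{5/2}).
$$

The proof uses an auxiliary dynamics. For $y=(y_1,\dots,y_n)$ and $y_0=Z(0)$, the *pinned dynamics* on $[0,t]$ follows (1.2), except that $Z$ is reset to $y_i$ at each time $t_i$, $1\le i\le n$. The background is not reset. We write

$$
\Xi_i(\vartheta,y)=Z(t_i^-),\qquad \Xi=(\Xi_1,\dots,\Xi_n).
$$

Note that $\Xi_i$ depends on $y$ only through $y_1,\dots,y_{i-1}$. For $y=Y$, the pinned dynamics is the true one. The two lemmas below are proved in Section 4.

**Lemma 2.1.** *On $\mathcal G$, the true dynamics on $[0,T]$ and every pinned dynamics satisfy*

$$
\|S\|\le C\ell,\qquad S=\mathcal PS^0+\varepsilon R*u(Z)+O(\varepsilon^4).
$$

**Lemma 2.2.** *For $y\in\mathcal Y_n$ and $\alpha\le m$, there is a vector field $W$ on $\mathcal G$, smooth in $\vartheta$, such that for the dynamics pinned at $y$:*

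1. *$\partial_W\Xi=0$ and $|W|_*\le C$;*
2. *$\operatorname{div}_\vartheta W=-(\mathcal P\tilde S^0)^\alpha(t)+O(\varepsilon^2\ell^2)$;*
3. *$\displaystyle\partial_WZ(t)=\varepsilon\sum_\beta\int_0^\infty\Gamma^{\alpha\beta}(r)\,X_{u^\beta_{-r}}(Z(t))\,dr+O(\varepsilon^2\ell^6)$.*

*Proof of Proposition 2.1.* By approximation in $L^1$ of the law of $Y$, we may assume that $G$ is continuous with support in $\mathcal Y_n$. Set $F=\{\psi,u\}$, so that $\frac d{dt}\psi=\varepsilon F(Z(t),Y)\cdot S(t)$.

**The friction.** On $\mathcal G$, Lemma 2.1 and (1.2) give $|Z(t-r)-\Phi^*_{-r}Z(t)|\le C\varepsilon\ell^3$ for $0\le r\le\ell$. Since $t\ge\ell$ and $R$ decays rapidly,

$$
S(t)=\mathcal P\tilde S^0(t)+\varepsilon\int_0^\infty R(r)\,u_{-r}(Z(t))\,dr+O(\varepsilon^2\ell^3+|\bar S|).
$$

The integral yields the second term of (2.2). In view of (1.3) and of $\varepsilon^3\ell^6\le\varepsilon^{5/2}$, it remains to prove, for each $\alpha$,

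$$
\mathbb E\big[\chi GF^\alpha\,(\mathcal P\tilde S^0)^\alpha(t)\big]=\varepsilon\,\mathbb E\Big[\chi G\sum_\beta\int_0^\infty\Gamma^{\alpha\beta}(r)\{F^\alpha,u^\beta_{-r}\}\,dr\Big]+O(\varepsilon^2\ell^6),\tag{2.3}
$$

where the functions are evaluated at $(Z(t),Y)$.

**Integrating by parts at fixed record.** Let $\kappa>0$, and let $\xi_1,\dots,\xi_n$ be standard Gaussian vectors of $\mathbb R^{2d}$, independent of each other and of the initial data. Define recursively

$$
Y^\kappa_i=\Xi_i(\vartheta,Y^\kappa_1,\dots,Y^\kappa_{i-1})+\kappa\xi_i .
$$

Given the initial data, $Y^\kappa$ has density $y\mapsto p_\kappa(y-\Xi(\vartheta,y))$, where $p_\kappa$ is the centered Gaussian density of covariance $\kappa^2I$.

Put $K(\vartheta,y)=\chi\,G(y)\,F^\alpha(Z(t),y)$, with $Z(t)$ computed in the pinned dynamics. For fixed $y$, the field $KW$ extended by zero is Lipschitz on the torus of initial angles. By Lemma 2.2(1), the function $p_\kappa(y-\Xi)$ has zero derivative along $W$. Therefore

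$$
\int\operatorname{div}_\vartheta(KW)\;p_\kappa(y-\Xi(\vartheta,y))\,d\vartheta=0.
$$

Integrating over $y$ and over the initial actions gives

$$
\mathbb E\big[\operatorname{div}_\vartheta(KW)(\vartheta,Y^\kappa)\big]=0.\tag{2.4}
$$

**The diffusion.** By Lemma 2.2 and (2.1), uniformly in $y$,

$$
\operatorname{div}_\vartheta(KW)=-\chi GF^\alpha\,(\mathcal P\tilde S^0)^\alpha(t)+\varepsilon\chi G\sum_\beta\int_0^\infty\Gamma^{\alpha\beta}(r)\{F^\alpha,u^\beta_{-r}\}\,dr+O\big(\varepsilon^2\ell^6+\mathbf 1_{Q\ge1}\big).
$$

The two explicit terms are bounded and continuous in $y$. At fixed $N$, we have $Y^\kappa\to Y$ almost surely as $\kappa\to0$. Inserting the last identity in (2.4) and letting $\kappa\to0$ proves (2.3). ∎

### 2.2 The limiting coefficients

**Lemma 2.3.** *One has $\mathcal A\psi=a:\nabla^2\psi+b\cdot\nabla\psi$, where $a,b$ are smooth and bounded on $\mathbb T^d\times\mathbb R^d$, together with all their derivatives. The angular average of $\mathcal A\psi$ is $\mathcal L\psi$, and that of $a$ is $D$.*

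The computation is in Appendix A.2. Averaging (A3) over $\theta$ shows that $D\ge(c_0/\ell_0)I$ on $\overline{B'}$.

### 2.3 Tightness and conclusion

Let $\nu$ be the first index $i$ such that $J(t_i)\notin B'$. Set $\mathfrak t=t_{\nu+1}$ and $\hat J(t)=J(t\wedge\mathfrak t)$. For $t\in[t_{n+1},t_{n+2})$, the event $\{t<\mathfrak t\}$ is exactly $\{Y\in\mathcal Y_n\}$.

We may thus integrate Proposition 2.1 in time. If $G$ and $\psi$ depend on the record only up to time $t_i$, then for $t_{i+1}\le t\le T$,

$$
\mathbb E\Big[\chi G\Big(\psi(\hat J(t))-\psi(\hat J(t_{i+1}))-\varepsilon^2\int_{t_{i+1}}^t\mathbf 1_{r<\mathfrak t}\,\mathcal A\psi(Z(r))\,dr\Big)\Big]=O\big(\varepsilon^{5/2}(t-t_i)\big).\tag{2.5}
$$

Moreover, on $\mathcal G$ the action moves by at most $C\varepsilon\ell^2$ in any time interval of length $\ell$.

**Lemma 2.4.** *The processes $\hat J(\varepsilon^{-2}\cdot)$ are tight in $\mathcal C([0,\tau_*],\mathbb R^d)$.*

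*Proof.* As in [2, Appendix A.3], we apply the approximate martingale identity to the second and fourth powers of an increment. Let $\Theta(x)=|x|^2/(1+|x|^2)$, so that $|\mathcal A\Theta|\le C$ and $|\mathcal A(\Theta^2)|\le C\Theta$, also after a translation of $\Theta$. With $\tau=\varepsilon^2(t-t_i)$, identity (2.5) gives successively

$$
\mathbb E\big[\chi\,\Theta(\hat J(t)-\hat J(t_i))\big]\le C(\varepsilon^2\ell^4+\tau),
$$

$$
\mathbb E\big[\chi\,\Theta^2(\hat J(t)-\hat J(t_i))\big]\le C\big(\varepsilon^4\ell^8+\tau(\varepsilon^2\ell^4+\tau+\varepsilon^{1/2})\big).
$$

For $\tau\ge\varepsilon^2$, the last bound is $O(\tau^{5/4})$. On $\{\chi=1\}$, an increment between two times $t_i<t_j$ therefore exceeds $\lambda\le1$ with probability $O(\lambda^{-4}(\varepsilon^2(t_j-t_i))^{5/4})$. Kolmogorov's dyadic chaining controls the modulus of continuity along the times $t_i$. Between these times, the oscillation is $O(\varepsilon\ell^2)$. We conclude with (2.1). ∎

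It remains to average over the angle. As for stochastic perturbations of multifrequency systems [10], ellipticity prevents the action from staying near a resonance.

**Lemma 2.5.** *Let $g$ be smooth, with zero angular average and compact support in $\mathbb T^d\times B'$. Then, uniformly in $0\le s\le t\le T$,*

$$
\mathbb E\Big[\chi\,\Big|\varepsilon^2\int_s^t\mathbf 1_{r<\mathfrak t}\,g(Z(r))\,dr\Big|\Big]\longrightarrow0 .
$$

*Proof.* The Fourier series of $g$ converges uniformly, so we may take $g=g_k(J)e^{ik\cdot\theta}$ with $k\ne0$. Fix $\varrho>0$. Split $g$ smoothly into a part supported in $\{|k\cdot\Omega_*|\ge\varrho/2\}$ and a part supported in $\{|k\cdot\Omega_*|\le\varrho\}$.

The first part equals $\Omega_*\cdot\nabla_\theta g^\sharp$ for a smooth, compactly supported $g^\sharp$. Along the motion on $\mathcal G$, it equals $\frac d{dr}g^\sharp(Z(r))+O_\varrho(\varepsilon\ell)$. Its contribution tends to zero.

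For the second part, choose $\zeta\in\mathcal C_c^\infty(B')$, nonnegative and equal to $1$ on the support of $g_k$. Choose a smooth function $\phi$ with $\phi(0)=\phi'(0)=0$ and $\mathbf 1_{[-\varrho,\varrho]}\le\phi''\le\mathbf 1_{[-2\varrho,2\varrho]}$. For $\psi=\zeta\,\phi(k\cdot\Omega_*)$ and $e=\nabla^2h_*\,k$, we have

$$
\psi=O(\varrho),\qquad \mathcal A\psi=\zeta\,\phi''(k\cdot\Omega_*)\;e\cdot a\,e+O(\varrho),
$$

with constants depending on $k$ and $\zeta$.

Apply (2.5) with $i=0$, and cut the time integral into intervals of length $\ell_0$. On each of them, $Z$ follows $\Phi^*$ up to $O(\varepsilon\ell)$. Since $|e|$ is bounded below on $\overline{B'}$, assumption (A3) gives

$$
\limsup\ \mathbb E\Big[\chi\,\varepsilon^2\int_0^{T\wedge\mathfrak t}\zeta(J(r))\,\mathbf 1_{|k\cdot\Omega_*(J(r))|\le\varrho}\,dr\Big]\le C\varrho .
$$

This bounds the second part, and we let $\varrho\to0$. ∎

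*Proof of Theorem 1.* Let $\mathcal J$ be a limit point of $\hat J(\varepsilon^{-2}\cdot)$, and let $\psi\in\mathcal C_c^\infty(B')$. By Lemmas 2.3 and 2.5, we can replace $\mathcal A\psi(Z(r))$ by $\mathcal L\psi(\hat J(r))$ in (2.5). The indicator of $\{r<\mathfrak t\}$ can then be removed. Indeed, after time $\mathfrak t$ the point $\hat J$ is within $C\varepsilon\ell^2$ of the complement of $B'$, hence outside the support of $\psi$.

Taking for $G$ bounded continuous functions of finitely many past values of $\hat J$, we find that

$$
\psi(\mathcal J_\tau)-\int_0^\tau\mathcal L\psi(\mathcal J_s)\,ds
$$

is a martingale. The coefficients of $\mathcal L$ are smooth, and $D$ is uniformly positive definite on $\overline{B'}$. For such an operator, the martingale problem determines the law of the process up to its exit from any ball $B''\Subset B'$ [19, Chapters 6 and 10].

Take $B\Subset B''$. By ellipticity, the exit times of $\mathcal J$ from $B$ and from $\overline B$ agree almost surely. Stopping at the exit from $B$ is thus almost surely continuous at $\mathcal J$. Finally, $J$ and $\hat J$ coincide up to that exit. The theorem follows. ∎

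## 3 The good set

Let $g=(-\Delta_\theta)^{-1}\tilde w$ and $g_t=g\circ\Phi_t$. The function $g$ is smooth and bounded with all its derivatives. Define the empirical kernels

$$
R_N(t,s)=\frac1N\sum_j\{w_t,w_s\}(z_j(0)),\qquad \Gamma_N(t,s)=\frac1N\sum_j\big((\nabla_\theta w_t)^T\nabla_\theta g_s\big)(z_j(0)).
$$

Their expectations are $R_0(t-s)$ and, after an integration by parts in $\theta$, $\Gamma_0(t-s)$.

**Definition 3.1.** We set $Q=\max\{(\|\tilde S^0\|_T+|\bar S|)/\ell,\ T^5\rho\}$, where

$$
\rho=\sup_{s,t\in[0,T]}\Big(|R_N(t,s)-R_0(t-s)|+|\Gamma_N(t,s)-\Gamma_0(t-s)|\Big).
$$

For $t,s\in[0,T]$, we shall use repeatedly

$$
\|X_{w_t}\|_{\mathcal C^k}\le C_kT^{k+1},\qquad \|\{w_t,w_s\}\|_{\mathcal C^k}\le C_kT^{k+2}.\tag{3.1}
$$

**Lemma 3.1.** *The function $Q$ satisfies (2.1).*

*Proof.* Given the actions, $\tilde S^0(t)$ and its time derivative are sums of independent centered terms bounded by $CN^{-1/2}(1+|J_j(0)|)$. Hoeffding's and Jensen's inequalities, together with $N^{-1}\sum_jf_j=f$, bound all their moments. The Sobolev inequality in time then gives $\mathbb E\|\tilde S^0\|_T^p\le C_pT$. The sum $\bar S$ is centered, with independent terms of size $O(N^{-1/2})$, so its moments are bounded too. The first entry of the maximum is therefore at least $1$ with probability $O(T\ell^{-p})$, for every $p$.

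For $i,i'\in\{0,1\}$, the summands of $\partial_t^i\partial_s^{i'}R_N$ and $\partial_t^i\partial_s^{i'}\Gamma_N$ are independent and bounded by $CN^{-1}T^2(1+|J_j(0)|)^2$. These derivatives have variance $O(T^4/N)$. The Sobolev inequality in each time variable gives $\mathbb E\rho^2\le CT^6/N=O(T^{-14})$. Hence $\mathbb P[T^5\rho\ge1]=O(T^{-4})$.

Finally, $\|\partial_VS^0\|\le C|V|_*$. By (3.1), the derivatives of $R_N$ and $\Gamma_N$ along $V$ are $O(T^3N^{-1/2}|V|_*)$, which is $O(T^{-7}|V|_*)$. ∎

## 4 Controls on the pinned dynamics

### 4.1 Response of the background

For a bounded function $\varphi$, let $z_j^\varphi$ solve the second equation of (1.2) with this prescribed $\varphi$. Define the remainder $\mathcal E$ by

$$
\frac1{\sqrt N}\sum_jw(z_j^\varphi(t))=S^0(t)+R_0*\varphi(t)+\mathcal E(\vartheta,\varphi)(t).\tag{4.1}
$$

Its value at time $t$ depends only on the restriction of $\varphi$ to $[0,t]$.

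**Lemma 4.1.** *On $\mathcal G$ and for $\|\varphi\|\le T$, the remainder $\mathcal E$ and its first two derivatives in $(\vartheta,\varphi)$ are $O(\varepsilon^4)$ in the supremum norm. Here variations $(V,\delta\varphi)$ are measured by $|V|_*+\|\delta\varphi\|$.*

*Proof.* The flow $\Phi_t$ is symplectic, so $\zeta_j(t)=\Phi_{-t}z_j^\varphi(t)$ solves $\dot\zeta_j=N^{-1/2}X_{w_t}(\zeta_j)\varphi$. Differentiating $s\mapsto w_t(\zeta_j(s))$ gives

$$
\mathcal E(t)=\int_0^tE(t,s)\varphi(s)\,ds,\qquad E(t,s)=\frac1N\sum_j\{w_t,w_s\}(\zeta_j(s))-R_0(t-s).
$$

By (3.1), $|\zeta_j(s)-z_j(0)|\le CN^{-1/2}T^3$. The coefficient of the linearized equation has time integral $O(N^{-1/2}T^4)=o(1)$. For variations of norm at most $1$, Grönwall's lemma therefore bounds the first variation of $\zeta_j$ by $CN^{-1/2}T^2$, and the second by $CN^{-1}T^5$.

Using (3.1) again, $|E|\le\rho+CT^6N^{-1/2}$. The first and second variations of $E$ are $O(T^5N^{-1/2})$ and $O(T^8N^{-1})$. These three bounds are $O(T^{-4})$. The factor $\varphi$ and the time integral cost at most $T^2$. ∎

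### 4.2 Stability between two resets

**Lemma 4.2.** *Let $Z$ solve the first equation of (1.2) on $[s,s']$, with $s'-s\le2\ell$, a fixed initial point, and a prescribed $S$ with $\|S\|\le C\ell$. The first two derivatives of $Z$ with respect to $S$ are $O(\varepsilon\ell^2)$ in the supremum norm. Moreover,*

$$
\delta Z(s')=\varepsilon\int_s^{s'}X_{u_{r-s'}}(z)\,\delta S(r)\,dr+O(\varepsilon^2\ell^6\|\delta S\|),\tag{4.2}
$$

*both for $z=Z(s')$ and for $z=\Phi^*_{s'-s}Z(s)$.*

*Proof.* The path $\zeta(r)=\Phi^*_{s'-r}Z(r)$ joins these two points and solves $\dot\zeta=\varepsilon X_{u_{r-s'}}(\zeta)S$. We have $\|X_{u_{r-s'}}\|_{\mathcal C^k}\le C_k\ell^{k+1}$. Hence $\zeta$ moves by $O(\varepsilon\ell^3)$, and the coefficient of the linearized equation has time integral $O(\varepsilon\ell^4)=o(1)$.

For unit variations of $S$, the first variation of $\zeta$ is then $O(\varepsilon\ell^2)$, and the second is $O(\varepsilon^2\ell^5)$. In the linearized equation, dropping the linear term costs $O(\varepsilon\ell^4\cdot\varepsilon\ell^2)$, and replacing $\zeta(r)$ by $z$ costs $O(\varepsilon\ell^3\cdot\varepsilon\ell^3)$. This proves (4.2). The same bounds hold with any intermediate time in place of $s'$. ∎

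*Proof of Lemma 2.1.* Insert $\varphi=\sigma S+\varepsilon u(Z)$ in (4.1) and solve the Volterra equation with Lemma A.1. This gives the exact identity

$$
S=\mathcal P\big(S^0+\mathcal E(\vartheta,\varphi)\big)+\varepsilon R*u(Z).\tag{4.3}
$$

As long as $\|\varphi\|_s\le T$, Lemma 4.1 applies on $[0,s]$, so that $\|S\|_s+\|\varphi\|_s\le C\ell$, which is much smaller than $T$. Since $S$ is continuous and $u$ is bounded, the bound holds on the whole interval. ∎

**Lemma 4.3.** *On $\mathcal G$, for every $y$, all $s\le t$ and all constant vectors $V,V'$, the pinned dynamics satisfies*

$$
\|\partial_VS-\mathcal P\partial_VS^0\|_s\le C\big(\varepsilon^2\ell^2\|\partial_VS^0\|_s+\varepsilon^4|V|_*\big),\tag{4.4}
$$

$$
\|\partial_VZ\|_s\le C\varepsilon\ell^2\,m_s(V),\qquad \|\partial_{V'}\partial_VZ\|_s\le C\varepsilon\ell^2\,m_s(V)\,|V'|_*,\tag{4.5}
$$

*where $m_s(V)=\|\partial_VS^0\|_s+\varepsilon^4|V|_*\le C|V|_*$.*

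*Proof.* The variations of $Z$ vanish at each reset. Lemma 4.2 thus gives $\|\partial_VZ\|_s\le C\varepsilon\ell^2\|\partial_VS\|_s$. Differentiating (4.3) and using Lemma 4.1,

$$
\|\partial_VS-\mathcal P\partial_VS^0\|_s\le C\varepsilon^4|V|_*+C\varepsilon^2\ell^2\|\partial_VS\|_s .
$$

Absorbing the last term gives (4.4), the bound $\|\partial_VS\|_s\le Cm_s(V)$, and the first part of (4.5).

Next, Lemma 4.2 gives

$$
\|\partial_{V'}\partial_VZ\|_s\le C\varepsilon\ell^2\big(\|\partial_{V'}\partial_VS\|_s+m_s(V)|V'|_*\big).
$$

Differentiate (4.3) twice, and use $\|\partial_{V'}\partial_VS^0\|\le CN^{-1/2}|V|_*|V'|_*$. We obtain

$$
\|\partial_{V'}\partial_VS\|_s\le Cm_s(V)|V'|_*+C\varepsilon^2\ell^2\|\partial_{V'}\partial_VS\|_s.
$$

Absorbing the last term again completes the proof. ∎

### 4.3 Vector fields which preserve the record

Let $\lambda$ be an $\mathbb R^m$-valued measure on $[0,T]$, of total variation $|\lambda|$. Define the vector field $V[\lambda]$ by

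$$
V[\lambda]_j=\frac1{\sqrt N}\int\nabla_\theta g_s(z_j(0))\,\lambda(ds),
$$

and write $\Gamma_0\lambda=\int\Gamma_0(\cdot-s)\lambda(ds)$. Directly from the definitions, on $\mathcal G$,

$$
\begin{gathered}
|V[\lambda]|_*\le C|\lambda|,\qquad |\partial_{V'}V[\lambda]|_*\le CN^{-1/2}|\lambda|\,|V'|_*,\\
\operatorname{div}V[\lambda]=-\int\tilde S^0\cdot d\lambda,\qquad \|\partial_{V[\lambda]}S^0-\Gamma_0\lambda\|\le CT^{-5}|\lambda|.
\end{gathered}\tag{4.6}
$$

Set $m[\lambda]=\|\Gamma_0\lambda\|_{t_n}+\varepsilon^4|\lambda|$, and let $|\cdot|_\infty$ be the maximum of the norms of the $n$ blocks of a vector of $(\mathbb R^{2d})^n$. By (4.5) and (4.6),

$$
|\partial_{V[\lambda]}\Xi|_\infty\le C\varepsilon\ell^2m[\lambda],\qquad |\partial_{V'}(\partial_{V[\lambda]}\Xi)|_\infty\le C\varepsilon\ell^2m[\lambda]\,|V'|_*.\tag{4.7}
$$

The adjoint $\mathcal P^*$ is bounded on measures and on bounded densities. Let $\mathcal K$ be the kernel of $\mathcal P\Gamma_0\mathcal P^*$, which is estimated in Lemma A.1. By (4.4) and (4.6),

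$$
\partial_{V[\mathcal P^*\lambda]}S=\mathcal K\lambda+O\big(\varepsilon^2\ell^2\|\Gamma_0\mathcal P^*\lambda\|+\varepsilon^4|\lambda|\big).\tag{4.8}
$$

We now build fields which move the coordinates of $\Xi$ independently. Let $E_\ell=\operatorname{diag}(\ell^{-1}I_d,I_d)$. For $s\in I_i$ with $i\le n$, set

$$
B_i(s)=E_\ell\,X_{u_{s-t_i}}(\Phi^*_\ell y_{i-1}).
$$

These matrices are uniformly bounded and do not depend on $\vartheta$. For $\gamma\in(\mathbb R^{2d})^n$, let $\lambda_\gamma$ have density $B_i(s)^T\gamma_i$ on each $I_i$, and vanish after $t_n$. Put

$$
V_\gamma=V[\mathcal P^*\lambda_\gamma],\qquad A\gamma=\partial_{V_\gamma}\Xi .
$$

Since $\varepsilon^4T\le1$, we have

$$
|\mathcal P^*\lambda_\gamma|\le CT|\gamma|_\infty,\qquad m[\mathcal P^*\lambda_\gamma]\le C|\gamma|_\infty.\tag{4.9}
$$

**Lemma 4.4.** *On $\mathcal G$ and for $y\in\mathcal Y_n$, one has $|A\gamma|_\infty\ge c\,\varepsilon\ell\,|\gamma|_\infty$ for all $\gamma$.*

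*Proof.* By (4.8), $\partial_{V_\gamma}S=\mathcal K\lambda_\gamma+O(\varepsilon^2\ell^2|\gamma|_\infty)$. By (A.1), the integral of $|\mathcal K|$ over $I_i\times I_i^c$ is $O(1)$. Hence (4.2) gives

$$
E_\ell(A\gamma)_i=\varepsilon\,\Sigma_i\gamma_i+O(\varepsilon|\gamma|_\infty),\qquad \Sigma_i=\iint_{I_i^2}B_i(s)\,\mathcal K(s,s')\,B_i(s')^Tds\,ds'.
$$

It is enough to prove that $\Sigma_i\ge c\ell I$. Take a unit vector $\gamma_i=(q,p)$ and let $z(s)=\Phi^*_{s-t_{i-1}}y_{i-1}$, whose action is constant and lies in $B'$. Then

$$
B_i(s)^T\gamma_i=-\nabla_\theta u(z(s))^TP(s)+O(\ell^{-1}),\qquad P(s)=p+\frac{t_i-s}\ell\,\nabla^2h_*\,q .
$$

In the double integral $\gamma_i\cdot\Sigma_i\gamma_i$, each of the following operations costs $O(1)$, by (A.1) and the decay of $\Gamma$:

- dropping the terms $O(\ell^{-1})$;
- replacing $\mathcal K(s,s')$ by $\Gamma(s-s')$;
- replacing $P(s')$ by $P(s)$ in the region $s'<s$, which accounts for half of the integral by symmetry;
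- extending the integral over $s'$ in that region to $(-\infty,s)$.

We obtain

$$
\gamma_i\cdot\Sigma_i\gamma_i=2\int_{I_i}P(s)\cdot a(z(s))P(s)\,ds+O(1).
$$

On an interval of length $\ell_0$, $P$ varies by $O(\ell^{-1})$. By (A3), the right-hand side is therefore at least $c\int_{I_i}|P|^2-C$. Since $\nabla^2h_*$ is invertible, this is at least $c'\ell$. ∎

*Proof of Lemma 2.2.* Let $\lambda^t=\mathcal P^*(e_\alpha\delta_t)$, where $e_\alpha$ is a basis vector of $\mathbb R^m$, and set $W^0=V[\lambda^t]$. We define

$$
\beta=\partial_{W^0}\Xi,\qquad \gamma=A^{-1}\beta,\qquad W=W^0-V_\gamma .
$$

Here $\gamma$ depends smoothly on $\vartheta$, and the correction is absent if $n=0$. By construction, $\partial_W\Xi=0$.

**Size of the correction.** We have $|\lambda^t|\le C$ and $|\Gamma_0\lambda^t(s)|\le C_p\langle t-s\rangle^{-p}$. Since $t-t_n\ge\ell$, this gives $m[\lambda^t]\le C\varepsilon^4$. By (4.7), Lemma 4.4 and (4.9),

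$$
|\gamma|_\infty\le C\varepsilon^4\ell,\qquad |V_\gamma|_*\le C\varepsilon^2\ell .\tag{4.10}
$$

This proves (1).

**The divergence.** By (4.6), $\operatorname{div}W^0=-(\mathcal P\tilde S^0)^\alpha(t)$. Write $V_\gamma=\sum_k\gamma^kV^k$, where $k$ runs over the $2dn\le CT/\ell$ scalar coordinates. Each $V^k$ comes from a bounded density on a single interval $I_i$, so $|V^k|_*\le C\ell$. We have

$$
\operatorname{div}V_\gamma=-\int\tilde S^0\cdot d(\mathcal P^*\lambda_\gamma)+\sum_k\partial_{V^k}\gamma^k .
$$

The first term is $O(\ell T|\gamma|_\infty)=O(\varepsilon^2\ell^2)$. For the second, use

$$
\partial_{V^k}\gamma=A^{-1}\big(\partial_{V^k}\beta-(\partial_{V^k}A)\gamma\big).
$$

By (4.7) and (4.9), the expression in parentheses is $O(\varepsilon\ell^3(\varepsilon^4+|\gamma|_\infty))$. Lemma 4.4 and (4.10) then give $|\partial_{V^k}\gamma|_\infty\le C\varepsilon^4\ell^3$. The sum over $k$ is $O(\varepsilon^2\ell^2)$, which proves (2).

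**The effect at time $t$.** By (4.8), (A.1) and $t\ge\ell$, we have $\partial_{W^0}S(s)=\Gamma(s-t)e_\alpha+O(\varepsilon^2\ell^2)$ on $[0,t]$. Apply (4.2) on $[t_n,t]$ with $z=Z(t)$. Using $\Gamma(-r)=\Gamma(r)^T$ and the decay of $\Gamma$, we obtain the formula in (3) for $W^0$. By (4.5) and (4.10), the correction $V_\gamma$ adds only $O(\varepsilon^3\ell^3)$. ∎

## A Technical lemmas

### A.1 Decay of the kernels

**Lemma A.1.** *The kernels $\Gamma_0,R_0,\Gamma$ on $\mathbb R$, and $R$ on $\mathbb R_+$, are $O(\langle t\rangle^{-p})$ for every $p$. The equation $S=F+R_0\sigma*S$ is solved by $S=\mathcal PF$, and $\mathcal PR_0=R$. For $s,t\ge0$,*

$$
|\mathcal K(t,s)-\Gamma(t-s)|\le C_p\,\langle t-s\rangle^{-p}\,\langle t\wedge s\rangle^{-p}.\tag{A.1}
$$

*Proof.* An integration by parts gives $\langle\{g,g'\}\rangle=(2\pi)^{-d}\iint g\,\nabla f\cdot\nabla_\theta g'$ for smooth bounded $g,g'$ with bounded derivatives. Therefore

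$$
\Gamma_0(t)=\sum_{k\ne0}\int e^{itk\cdot\Omega}\,\hat w_k\hat w_k^*\,f\,dJ,\qquad R_0(t)=-i\sum_{k\ne0}\int e^{itk\cdot\Omega}\,\hat w_k\hat w_k^*\;k\cdot\nabla f\,dJ.\tag{A.2}
$$

By (A1), the phases have no critical point on the support of $f$. Repeated integration by parts in $J$ gives the decay of $\Gamma_0$ and $R_0$.

The Paley–Wiener theorem [11, Chapter 2, Theorem 4.1] states the following. If $L\in L^1(\mathbb R_+)$ and $I-\int_0^\infty e^{i\omega t}L(t)\,dt$ is invertible for $\operatorname{Im}\omega\ge0$, there is $r\in L^1(\mathbb R_+)$ with $r=L+L*r=L+r*L$. Take $L=R_0\sigma$. Then $R=R_0+r*R_0$ and $R\sigma=r$, which gives the solution formula.

The function $t^pR$ solves the same Volterra equation as $R$, with source
$$t^pR_0+\sum_{i=1}^p\binom pi(t^iL)*(t^{p-i}R).$$
By induction, it belongs to $L^1\cap L^\infty$. This proves the decay of $R$, and that of $\Gamma$ follows.

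Finally, $\mathcal K(t,s)$ is the integral defining $\Gamma(t-s)$, restricted to $r\le t$ and $r'\le s$. The difference is both $O(\langle t-s\rangle^{-2p})$ and $O(\langle t\wedge s\rangle^{-2p})$. This gives (A.1). ∎

### A.2 Proof of Lemma 2.3

We have $\{\psi,u^\alpha\}=-\nabla\psi\cdot\nabla_\theta u^\alpha$, and the derivatives of $u_{-r}$ grow polynomially in $r$. This gives the form of $\mathcal A$ and the bounds on $a$ and $b$.

To average over $\theta$, use $\{g,g'\}=\nabla_\theta\cdot(g\nabla_Jg')-\nabla_J\cdot(g\nabla_\theta g')$. Set $\omega_k=k\cdot\Omega_*(J)$, and

$$
\hat\Gamma(\omega)=\int_{\mathbb R}e^{i\omega r}\Gamma(r)\,dr,\qquad \tilde R(\omega)=\int_0^\infty e^{i\omega r}R(r)\,dr,
$$

with the same notation for $\Gamma_0$ and $R_0$. Pairing $k$ with $-k$, the average of (2.2) is $\nabla\cdot(D\nabla\psi)+\Lambda\cdot\nabla\psi$, where

$$
D=\frac12\sum_kk\otimes k\;\hat u_k^T\,\hat\Gamma(\omega_k)\,\overline{\hat u_k},\qquad \Lambda=\sum_kk\,\operatorname{Im}\big(\hat u_k^T\,\tilde R(\omega_k)\,\overline{\hat u_k}\big).
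$$

The same expansion shows that $D$ is the average of $a$.

From the definitions, $\tilde R=\mathsf M^{-1}\tilde R_0$ and $I+\tilde R\sigma=\mathsf M^{-1}$. Since $\sigma$ is real and symmetric,

$$
\hat\Gamma=\mathsf M^{-1}\hat\Gamma_0(\mathsf M^{-1})^*,\qquad \tilde R-\tilde R^*=\mathsf M^{-1}(\tilde R_0-\tilde R_0^*)(\mathsf M^{-1})^*.
$$

Moreover $R_0(r)^T=-R_0(-r)$, so $\tilde R_0-\tilde R_0^*$ is the Fourier transform of $R_0$ on the whole line. Changing $k$ into $-k'$ in (A.2), we find

$$
\hat\Gamma_0(\omega)=2\pi\sum_{k'\ne0}\int\delta(\omega-k'\cdot\Omega)\,\overline{\hat w_{k'}}\,\hat w_{k'}^T\,f\,dJ',
$$

$$
(\tilde R_0-\tilde R_0^*)(\omega)=2\pi i\sum_{k'\ne0}\int\delta(\omega-k'\cdot\Omega)\,\overline{\hat w_{k'}}\,\hat w_{k'}^T\;k'\cdot\nabla f\,dJ'.
$$

These integrals are well defined by (A1) and the coarea formula. Substituting them gives (1.4) and (1.5). ∎
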